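\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}

\newtheorem{theor}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Smooth, Compactly Supported, Recurrent Solutions of the Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The incompressible Euler equations are known to have smooth quasi-periodic solutions on tori, made of vortices that travel along closed straight lines. In Euclidean space, a rigid rotation can replace these lines when the dimension is even, but this argument fails when it is odd.

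We construct smooth, compactly supported, non-stationary periodic and almost periodic Euler flows, with arbitrary frequencies, on $\R^n$ for every $n\geq 2$ other than $3$. We also construct a smooth Euler flow that returns arbitrarily close to its initial datum in the $C^\infty$ topology, although all its Sobolev norms of positive order are unbounded. It exists on the flat torus $\T^n$ for $n\geq5$, and with compact support on $\R^n$ for $n=8$ and $n\geq 10$.
\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

\subsection{Overview}

Let $n\geq 2$ and set $\T=\R/2\pi\mathbb{Z}$. We consider the \textit{Euler equations}
\begin{equation}\label{Euler}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0
\end{equation}
on $\R^n$ or $\T^n$, with the flat metric and without force. A solution on $\R^n$ is called \textit{localized} if $u$ and $p$ are $C^\infty$ on $\R\times\R^n$ and vanish outside a compact subset of $\R^n$ that does not depend on time. A global smooth solution is called \textit{recurrent} if $u(T_j)\to u(0)$ in $C^\infty$ along some sequence $T_j\to+\infty$.

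Stationary localized solutions are elementary in even dimension. In dimension three they were discovered by Gavrilov \cite{Gav}, and other constructions are given in \cite{CLV} and \cite{EF}. Our first question is whether a localized solution can be periodic in time without being stationary.

On tori, Crouseilles and Faou \cite{CF} obtained quasi-periodic solutions in dimension two by letting a locally constant shear flow carry localized vortices. Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT} extended this to $\T^n$ for $n=3$ and for even $n$, and left the odd dimensions $n\geq5$ open. Franzoi and Montalto \cite{FM} obtained almost periodic solutions in the same dimensions. In these works the vortices travel along straight lines, which cannot remain in a compact subset of $\R^n$. Other recent non-stationary examples are vortex rings \cite{GHH}, whose velocity extends to infinity, and explicit flows on Riemannian manifolds \cite{HP}.

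In the plane there is a well-known substitute for the shear flow: a small radial vortex may be placed off-center in the rigidly rotating core of a larger one. This works in all even dimensions, where we claim no novelty. In odd dimension a rotation has an axis, and it creates no pressure gradient that could confine the flow along this axis. To our knowledge, no non-stationary localized solution was known in any odd dimension.

Our second question concerns the growth of norms. The smooth solutions above have bounded derivatives for all times. At the other extreme, the classical examples of unbounded growth \cite{Yud}, \cite{KS} and of wandering solutions \cite{Nad} rely on a stretching that is never undone. One may therefore ask whether unbounded growth excludes recurrence. For the cubic Szeg\H{o} equation, G\'erard and Grellier \cite{GG} proved that it does not. We know of no such example for the Euler equations.

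\subsection{Main Results}

We answer the first question in all dimensions but three.

\begin{theor}\label{MainA}
Let $n\geq2$, $n\neq3$, and let $B\subset\R^n$ be an open ball.
\begin{enumerate}
\item For all $T>0$, $k\in\mathbb{N}$ and $\varepsilon>0$, there is a localized solution of \eqref{Euler}, supported in $B$, with minimal period $T$ and with $C^k(\R\times\R^n)$ norm at most $\varepsilon$.
\item For every finite or infinite sequence $\omega=(\omega_j)_{j\in I}$ of positive numbers, there is a continuous injective map $\mathcal{U}:\T^I\to C^\infty(\R^n,\R^n)$ such that, for all $\theta\in\T^I$, the map $t\mapsto\mathcal{U}(\theta+t\omega)$ is a localized solution supported in $B$.
\end{enumerate}
\end{theor}

The main tool is a lifting lemma. We consider families of planar Euler flows indexed by a parameter $s$, such that the derivative of the pressure with respect to $s$ is transported. These are the horizontal motions of a stratified fluid, with $s$ as the height. We show that the height can be replaced by the pressure of a Gavrilov flow in additional variables. The buoyancy is then supplied by the inertia of that flow. Keeping $s$ as the height gives a three-dimensional statement as well.

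\begin{theor}\label{MainB}
Let $N^2$ be any smooth function of $x_3$. Both conclusions of Theorem \ref{MainA} hold in $\R^3$, with $(u,p,b)$ smooth and supported in $B$, for the inviscid Boussinesq system
\begin{equation}\label{Bous}
\partial_tu+u\cdot\nabla u+\nabla p=b\,e_3,\qquad \partial_tb+u\cdot\nabla b+N^2u_3=0,\qquad \dv u=0 .
\end{equation}
\end{theor}

For the Euler equations themselves, we do not settle the case $n=3$. Proposition \ref{Obstruction} shows why our method cannot reach it.

The last theorem answers the second question in high dimension.

\begin{theor}\label{MainC}
Let $n=8$ or $n\geq10$. There exist a localized solution $u$ of \eqref{Euler} on $\R^n$ and times $T_j\to+\infty$ such that
\begin{enumerate}
\item $u(\pm T_j)\to u(0)$ in $C^\infty$;
\item $\Vert u(T_j/4)\Vert_{H^s}\to+\infty$ for every $s>0$;
\item $u$ is the uniform limit on $\R\times\R^n$ of periodic localized solutions.
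\end{enumerate}
A global smooth solution with the same properties exists on $\T^n$ for every $n\geq5$.
\end{theor}

The energy is conserved, so the case $s=1$ shows that the vorticity of this recurrent solution is unbounded in $L^2$.

\subsection{Structure of the Article}

Section \ref{SecTools} collects the scaling and gluing properties of localized solutions, together with the stationary flows that we need. In Section \ref{SecPeriodic} we prove the lifting lemma and construct the periodic solutions. They are assembled in Section \ref{SecRecurrent}, which ends the proofs of Theorems \ref{MainA} and \ref{MainB}. Section \ref{SecGrowth} is devoted to Theorem \ref{MainC}.

\section{Preliminary Tools and Properties}\label{SecTools}

The only external result on the Euler equations used in this paper is Gavrilov's theorem, stated below. For $0<S\leq\infty$, we write $\Vert\cdot\Vert_{k,S}$ for the $C^k$ norm in time and space on $\{|t|\leq S\}\times\R^n$.

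\subsection{Scaling and Gluing}

Fix $r>0$ and $x_0\in\R^n$. If $(u,p)$ solves \eqref{Euler}, then so does
\begin{equation}\label{Scaling}
\mathcal{S}_\lambda(u,p)(t,x)=\big(\lambda r\,u,\ \lambda^2r^2\,p\big)\Big(\lambda t,\frac{x-x_0}{r}\Big),\qquad\lambda>0 .
\end{equation}
A suitable choice of $r$ and $x_0$ sends a given compact set into a given ball. Periods are divided by $\lambda$, and
\begin{equation}\label{ScalingBound}
\Vert\mathcal{S}_\lambda(u,p)\Vert_{k,S}\leq C_{k,r}\,\lambda\,\Vert(u,p)\Vert_{k,S}\qquad\text{for }\lambda\leq1 .
\end{equation}

Given the ball $B$, we fix once and for all open balls $(B_j)_{j\geq1}$ whose concentric doubles $2B_j$ are pairwise disjoint and lie in one compact subset of $B$.

\begin{lem}\label{Gluing}
Let $(u_j,p_j)$ be localized solutions supported in $B_j$. Assume that $\Vert(u_j,p_j)\Vert_{j,S_j}\leq2^{-j}$, where $S_j\in(0,\infty]$ tends to infinity. Then $\sum_j(u_j,p_j)$ is a localized solution supported in $B$.
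\end{lem}

\begin{proof}
The partial sums are solutions because the supports are disjoint. They converge for the norm $\Vert\cdot\Vert_{k,S}$, for all $k$ and all finite $S$.
\end{proof}

\subsection{Isobaric Cores}

\begin{defi}
An \textit{isobaric core} in $\R^m$ consists of an open set $O\subset\R^m$, a smooth, proper and surjective function $\Pi:O\to[0,1)$, and a smooth vector field $U$ on $O$, such that
\begin{equation}\label{Core}
\dv U=0,\qquad U\cdot\nabla U=-\nabla\Pi,\qquad U\cdot\nabla\Pi=0 .
\end{equation}
\end{defi}

\begin{theo}[Gavrilov {\cite[Lemma 4 and Section 3]{Gav}}]\label{Gavrilov}
On a neighbourhood of a circle $\mathcal{C}\subset\R^3$, there exist a smooth function $\Pi_0$, null on $\mathcal{C}$ and positive elsewhere, and a vector field $U_0$, smooth outside $\mathcal{C}$, that satisfy \eqref{Core} outside $\mathcal{C}$.
\end{theo}

\begin{prop}\label{CoreExists}
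Isobaric cores exist in $\R^m$ for every $m\geq2$.
\end{prop}

\begin{proof}
In $\R^2=\mathbb{C}$, take $O=\{|x|^2<2\}$, $\Pi=|x|^2/2$ and $U=ix$.

In $\R^3$ we use Gavrilov's cut-off. Let $V$ be a closed solid torus around $\mathcal{C}$ on which Theorem \ref{Gavrilov} applies. Choose $0<c<\min_{\partial V}\Pi_0$ and set $O=\{x\in V\mid\Pi_0(x)<c\}$. Then $O$ is open, and $\Pi_0:O\to[0,c)$ is proper and surjective. Let $\varphi$ be smooth, null on $(-\infty,c/2]$ and positive on $(c/2,c]$, with $\int_0^c\varphi^2=1$. Set
\[
U=\varphi(\Pi_0)\,U_0,\qquad \Pi=\int_0^{\Pi_0}\varphi^2 .
\]
These are smooth on $O$, and $\Pi:O\to[0,1)$ is proper and surjective. Since $U_0\cdot\nabla\Pi_0=0$, we have $\dv U=0$, $U\cdot\nabla\Pi=0$ and $U\cdot\nabla U=-\varphi(\Pi_0)^2\nabla\Pi_0=-\nabla\Pi$.

Finally, two cores $(O_1,\Pi_1,U_1)$ and $(O_2,\Pi_2,U_2)$ give a core in the product space, with
\[
U=\big(U_1(x_1),U_2(x_2)\big),\qquad \Pi=\Pi_1(x_1)+\Pi_2(x_2),\qquad O=\{\Pi<1\}\subset O_1\times O_2 .
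\]
Indeed, \eqref{Core} holds componentwise, and for $s<1$ the set $\{\Pi\leq s\}$ is closed in the compact set $\{\Pi_1\leq s\}\times\{\Pi_2\leq s\}$. Every $m\geq2$ is a sum of twos and threes.
\end{proof}

\subsection{Cut-off Functions with Smooth Square Roots}

The derivatives of our pressures will be squares of speeds, so we need the following profiles.

\begin{lem}\label{Profile}
Let $s_0<s_1$ and $c\geq0$. There exist smooth functions $f,g:\R\to[0,\infty)$, null on $[s_1,\infty)$, such that $(f^2)'=-g^2$, $f>0$ on $(-\infty,s_1)$, and $g=c$ on $(-\infty,s_0]$.
\end{lem}

\begin{proof}
Choose a smooth $g\geq0$ that equals $c$ on $(-\infty,s_0]$, vanishes on $[s_1,\infty)$, and equals $(s_1-s)^{-1}e^{-1/(2(s_1-s))}$ just to the left of $s_1$. Set $f(s)=(\int_s^\infty g^2)^{1/2}$. This function is positive, hence smooth, on $(-\infty,s_1)$. Just to the left of $s_1$ it equals $e^{-1/(2(s_1-s))}$, so it is smooth on $\R$.
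\end{proof}

\section{Construction of the Periodic Solutions}\label{SecPeriodic}

We first explain how a family of planar flows lifts to a single flow in higher dimension. We then construct periodic families, and add to them a stationary background that allows the lift. In this section, $y\in\R^2=\mathbb{C}$ and $\sigma=|y|^2/2$.

\subsection{Layered Solutions and Their Lifts}

\begin{defi}
A \textit{layered solution} is a pair of smooth maps $v(t,y,s)\in\R^2$ and $P(t,y,s)\in\R$, defined on $\R\times\R^2\times\R$, such that
\begin{equation}\label{Layered}
\dv_yv=0,\qquad D_vv=-\nabla_yP,\qquad D_v(\partial_sP)=0,\qquad\text{where }D_v=\partial_t+v\cdot\nabla_y .
\end{equation}
\end{defi}

\begin{rem}\label{Radial}
If $a(\sigma,s)$ and $P(\sigma,s)$ are smooth and $\partial_\sigma P=a^2$, then $(iay,P)$ is a stationary layered solution. Indeed, $D_v$ annihilates every function of $(\sigma,s)$, and $D_vv=-a^2y=-\nabla_yP$.
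\end{rem}

\begin{lem}[Lifting lemma]\label{Lift}
Let $(O,\Pi,U)$ be an isobaric core in $\R^m$ and let $(v,P)$ be a layered solution. Assume that $\partial_sP=\chi^2$ for a smooth function $\chi$ with $D_v\chi=0$. Assume also that, for some $s_1<1$ and $R>0$, the maps $v$, $P$ and $\chi$ vanish whenever $s\geq s_1$ or $|y|\geq R$. Then
\begin{equation}\label{LiftFormula}
u(t,x,y)=\Big(\chi\big(t,y,\Pi(x)\big)\,U(x),\ v\big(t,y,\Pi(x)\big)\Big),\qquad p(t,x,y)=P\big(t,y,\Pi(x)\big),
\end{equation}
extended by zero for $x\notin O$, is a localized solution on $\R^{m+2}$.
\end{lem}

\begin{proof}
The pair vanishes outside $\{\Pi\leq s_1\}\times\{|y|\leq R\}$, which is compact in $O\times\R^2$. Hence the extension is smooth. We have
\[
\dv u=\chi\dv U+\partial_s\chi\;U\cdot\nabla\Pi+\dv_yv=0 .
\]
Set $D=\partial_t+u\cdot\nabla$. Since $U\cdot\nabla\Pi=0$, every function $F(t,y,s)$ satisfies $D[F(t,y,\Pi(x))]=(D_vF)(t,y,\Pi(x))$. Therefore
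\[
D(\chi U)=(D_v\chi)\,U+\chi^2\,U\cdot\nabla U=-\partial_sP\;\nabla\Pi=-\nabla_xp,\qquad Dv=D_vv=-\nabla_yp . \qedhere
\]
\end{proof}

\subsection{Periodic Layered Solutions}

We work in the open cylinders
\[
Q=\{|y|<4\}\times(\tfrac15,\tfrac45),\qquad Z=\{|y|<3\}\times(\tfrac25,\tfrac35).
\]

\paragraph{The Carrier.} Let $a(\sigma,s)$ be a smooth function which, seen as a function of $(y,s)$, has compact support in $Q$ and equals $1$ on $Z$. By Remark \ref{Radial},
\[
v_0=i\,a(\sigma,s)\,y,\qquad P_0=-\int_\sigma^\infty a(\sigma',s)^2\,d\sigma'
\]
is a layered solution with compact support in $Q$. On $Z$ we have $v_0=iy$ and $P_0=\sigma+c(s)$, for some smooth function $c$.

\paragraph{The Satellites.} Let $L\geq2$ be an integer. For $0\leq l<L$, set
\[
c_l(t)=2e^{i(t+2\pi l/L)},\qquad y_l=y-c_l(t),\qquad \sigma_l=|y_l|^2/2 .
\]
The centers are at mutual distance at least $4\sin(\pi/L)\geq8/L$. Hence the moving cylinders $Z_l=\{|y_l|<1/L\}\times(\frac25,\frac35)$ are disjoint and contained in $Z$. Choose a smooth function $\nu(\sigma,s)\geq0$ that is positive exactly when $\sigma<1/(8L^2)$ and $|s-\frac12|<\frac1{20}$. We define
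\begin{equation}\label{Satellites}
v=v_0+\sum_{l}i\,\nu(\sigma_l,s)\,y_l,\qquad P=P_0-\sum_{l}\int_{\sigma_l}^\infty(2\nu+\nu^2)(\sigma',s)\,d\sigma' .
\end{equation}
The terms of index $l$ have compact support in $Z_l$.

\begin{prop}\label{PeriodicLayered}
The pair \eqref{Satellites} is a $2\pi/L$-periodic layered solution, supported in a fixed compact subset of $Q$. The layer $v(t,\cdot,\frac12)$ has minimal period $2\pi/L$.
\end{prop}

\begin{proof}
Outside the supports of the satellites, the pair coincides with the carrier. So it suffices to check \eqref{Layered} in $Z_l$. There,
\[
v=ic_l+i(1+\nu)y_l,
\]
which is divergence free. Since $\dot c_l=ic_l$, we get $D_vy_l=i(1+\nu)y_l$. Thus $D_v\sigma_l=0$, and $D_v$ annihilates every function of $(\sigma_l,s)$. It follows that
\[
D_vv=-c_l-(1+\nu)^2y_l=-y-(2\nu+\nu^2)y_l=-\nabla_yP .
\]
Moreover $\partial_sP_0=c'(s)$ in $Z_l$. Hence $\partial_sP$ is a function of $(\sigma_l,s)$ there, and it is transported.

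A time shift by $2\pi/L$ permutes the satellites. Conversely, the support of $(v-v_0)(t,\cdot,\frac12)$ is the union of the disjoint closed discs of radius $1/(2L)$ centered at the points $c_l(t)$. It determines $t$ modulo $2\pi/L$.
\end{proof}

\subsection{The Stationary Background}

The function $\partial_sP$ above changes sign, so Lemma \ref{Lift} does not apply to it yet. We add a flow that is at rest in $Q$ and whose pressure increases with $s$.

\begin{prop}\label{Background}
Let $A>0$. There is a stationary layered solution $(v_A,P_A)$ with $v_A=0$ on $Q$ and with the following property. If $(v,P)$ is a layered solution supported in a fixed compact subset of $Q$, and if $\sup|\partial_sP|<A^2$, then $(v_A+v,P_A+P)$ satisfies the hypotheses of Lemma \ref{Lift} with $s_1=\frac9{10}$ and $R=5$. The function $\chi$ equals $\sqrt{A^2+\partial_sP}$ on $Q$, and does not depend on $(v,P)$ elsewhere.
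\end{prop}

\begin{proof}
Let $(f_2,g_2)$ be given by Lemma \ref{Profile} for the interval $[8,9]$ and the constant $0$. Then $f_2$ equals a positive constant $\kappa$ on $(-\infty,8]$. Let $(f_1,g_1)$ be given by the same lemma for the interval $[\frac45,\frac9{10}]$ and the constant $A/\kappa$. Set
\[
v_A=i\,f_1(s)\,g_2(\sigma)\,y,\qquad P_A=-f_1(s)^2f_2(\sigma)^2,\qquad \chi_A=g_1(s)\,f_2(\sigma).
\]
Since $\partial_\sigma P_A=f_1^2g_2^2$, this is a layered solution by Remark \ref{Radial}. We also have $\partial_sP_A=\chi_A^2$ and $D_{v_A}\chi_A=0$. The three maps vanish for $s\geq\frac9{10}$ and for $\sigma\geq9$.

On $Q$, we have $v_A=0$, $\nabla_yP_A=0$ and $\chi_A=A$. So the sum satisfies \eqref{Layered} on $Q$, and $\chi=\sqrt{A^2+\partial_sP}$ is smooth and transported there. Outside the support of $(v,P)$, the sum equals $(v_A,P_A)$ and we take $\chi=\chi_A$. The two definitions agree where both apply.
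\end{proof}

\subsection{Small Solutions with a Prescribed Period}

\begin{proof}[Proof of the first point of Theorem \ref{MainA}]
Let $n\geq4$. Fix an isobaric core in $\R^{n-2}$ and a number $A$ with $A^2>\sup|\partial_sP_0|$. Let $(\bar u,\bar p)$ be the lift of $(v_A+v_0,P_A+P_0)$. It is stationary and independent of $L$.

Fix $L$, and replace $\nu$ by $\delta\nu$ in \eqref{Satellites}. As $\delta\to0$, the pair $(v,P)$ tends to $(v_0,P_0)$ with all derivatives, uniformly in time. Hence, for $\delta>0$ small enough, Proposition \ref{Background} and Lemma \ref{Lift} give a localized solution $(u_L,p_L)$ such that
\[
\Vert(u_L,p_L)\Vert_{k,\infty}\leq\Vert(\bar u,\bar p)\Vert_{k,\infty}+1 .
\]
Its support lies in a compact set independent of $L$. It is $2\pi/L$-periodic, and this period is minimal by Proposition \ref{PeriodicLayered}, because $\Pi$ takes the value $\frac12$.

Choose $r$ and $x_0$ so that the scaling \eqref{Scaling} sends this compact set into $B$, and take $\lambda=2\pi/(LT)$. Then $\mathcal{S}_\lambda(u_L,p_L)$ has minimal period $T$. By \eqref{ScalingBound}, its norm tends to $0$ as $L\to\infty$.

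For $n=2$, the same argument applies to the single layer $(v,P)(t,y,\frac12)$ of \eqref{Satellites}.
\end{proof}

\section{Construction of Non-Periodic Recurrent Solutions}\label{SecRecurrent}

We now place a periodic solution in each ball $B_j$. Infinitely many shrinking cells were used for the Euler equations on tori in \cite{FM}. We then treat the Boussinesq system and explain what fails for the Euler equations in dimension three.

\subsection{Prescribing the Frequencies}

\begin{proof}[Proof of the second point of Theorem \ref{MainA}]
We index the frequencies by positive integers. By the first point, there are localized solutions $(u_j,p_j)$ supported in $B_j$, with minimal period $2\pi/\omega_j$ and $\Vert(u_j,p_j)\Vert_{j,\infty}\leq2^{-j}$. Set
\[
\mathcal{U}(\theta)=\sum_{j\in I}u_j(\theta_j/\omega_j,\cdot).
\]
The series converges in every $C^k$, uniformly in $\theta$, so $\mathcal{U}$ is continuous. The restriction of $\mathcal{U}(\theta)$ to $B_j$ determines $\theta_j$, as the proof of Proposition \ref{PeriodicLayered} shows. So $\mathcal{U}$ is injective. Lemma \ref{Gluing}, applied to time translates of the $(u_j,p_j)$, shows that $t\mapsto\mathcal{U}(\theta+t\omega)$ is a localized solution.
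\end{proof}

\begin{rem}
The closure of the orbit of $\mathcal{U}(0)$ is homeomorphic to the closure of $\R\omega$ in $\T^I$. For instance, $\omega_j=2^{-j}$ gives a recurrent, non-periodic solution whose orbit closure is the dyadic solenoid.
\end{rem}

\subsection{The Three-Dimensional Case}

\begin{proof}[Proof of Theorem \ref{MainB}]
Write the points of $\R^3$ as $(y,s)$. If $(v,P)$ is a layered solution, then $u=(v,0)$, $p=P$ and $b=\partial_sP$ solve \eqref{Bous}, whatever $N^2$ is. The class of layered solutions is preserved by the scaling \eqref{Scaling} in the variables $(y,s)$, by sums with disjoint supports, and by smooth limits. The two parts of the proof of Theorem \ref{MainA} therefore apply directly to \eqref{Satellites}, without background or lift. We use one more derivative of $P$ in order to bound $b$.
\end{proof}

Each satellite is a compactly supported perturbation of a rigid rotation, and it is stationary in the rotating frame. A homogeneous three-dimensional fluid has no such perturbation.

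\begin{prop}\label{Obstruction}
Let $\Omega\neq0$, and let $v\in C_c^\infty(\R^3,\R^3)$ be divergence free. If $v\cdot\nabla v+2\Omega\,e_3\times v$ is a gradient, then $v=0$.
\end{prop}

\begin{proof}
Set $w=\curl v+2\Omega e_3$. By hypothesis $w\times v$ is a gradient. Both fields are divergence free, so taking the curl shows that they commute. The field $w$ is bounded, hence complete, and its flow preserves the support of $v$ and the boundary of this support. On that boundary $\curl v=0$, so any orbit contained in it is a whole vertical line. The boundary is compact, hence empty, and so is the support.
\end{proof}

\section{Construction of a Recurrent Solution with Unbounded Vorticity}\label{SecGrowth}

In the previous sections the satellites move rigidly, and all norms stay bounded. To prove Theorem \ref{MainC}, we construct periodic solutions that create small scales and then remove them.

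\subsection{An Informal Discussion}

Identify $\R^4$ with the quaternions $\mathbb{H}$, and set
\[
q(\alpha)=\mathbf{i}\cos\alpha+\mathbf{j}\sin\alpha .
\]
Left multiplication by $q(\alpha)$ is antisymmetric and has square $-1$. The rotations $\dot y=q(\alpha)y$ thus have the same period and the same acceleration for all $\alpha$, and the pressure does not detect this angle. We use this twice.
\begin{enumerate}
\item In a first copy of $\mathbb{H}$, we let $\alpha$ vary quickly with the radius. Neighbouring spheres turn in different directions, so the flow is strongly sheared after a quarter of a period. After a full period, every particle is back in place. By slowing this motion down, we make it as small as we wish in $C^k$.
\item In a second copy of $\mathbb{H}$, the angle is a passive scalar transported by the first flow. It records the shear in a component of the velocity whose amplitude is unaffected by the slowing down.
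\end{enumerate}

\subsection{A Family of Periodic Solutions}

Write $n=m+8$, with $m=0$ or $m\geq2$, and fix an isobaric core $(O,\Pi,U)$ in $\R^m$. If $m=0$, we omit $x$ and $U$ and set $\Pi=0$. For $(x,y,z)\in O\times\mathbb{H}\times\mathbb{H}$, we write
\[
y=y_0+y_1\mathbf{i}+y_2\mathbf{j}+y_3\mathbf{k},\qquad \sigma=|y|^2/2,\qquad \tau=|z|^2/2 .
\]
Fix smooth functions $h,\gamma:\R\to[0,1]$ such that
\[
h=1\text{ on }(-\infty,\tfrac12],\quad h=0\text{ on }[\tfrac34,\infty),\qquad \gamma=0\text{ on }(-\infty,1],\quad\gamma=1\text{ on }[2,\infty).
\]
For parameters $K>0$ and $\omega\in[0,\frac12]$, set
\begin{align*}
\varrho&=\Pi(x)+\int_0^\sigma(\gamma+\omega)^2+\tau, & \xi&=q\big(K\sigma h(\sigma)\big),\\
\eta&=h(\sigma)\,h\big(4\Pi(x)+4\tau\big), & \beta&=\eta\,\langle e^{\omega t\xi},y\rangle ,
\end{align*}
where $e^{\omega t\xi}=\cos\omega t+\xi\sin\omega t$ and $\langle\cdot,\cdot\rangle$ is the Euclidean product. We define
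\begin{equation}\label{Family}
u^{K,\omega}=h(\varrho)\,\Big(U(x),\ \big(\gamma(\sigma)+\omega\big)\,\xi y,\ q(\beta)\,z\Big),\qquad p^{K,\omega}=-\int_\varrho^\infty h^2 .
\end{equation}
Both vanish outside the compact set $\{\Pi\leq\frac34,\ \sigma\leq3,\ \tau\leq\frac34\}$, and we extend them by zero to $\R^n$.

\begin{prop}\label{FamilyProp}
\begin{enumerate}
\item The pair \eqref{Family} is a localized solution. It is $2\pi/\omega$-periodic if $\omega>0$.
\item The velocity $|u^{K,\omega}|$ is bounded independently of $K$, $\omega$ and $t$.
\item There is a stationary pair $(u^*,p^*)$, independent of $K$, such that for all $K$, $k$ and $S<\infty$,
\[
\Vert(u^{K,\omega},p^{K,\omega})-(u^*,p^*)\Vert_{k,S}\longrightarrow0\quad\text{as }\omega\to0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
1. \textit{Incompressibility.} If $M(\sigma)$ is an antisymmetric matrix, then
\[
\dv_y\big(M(\sigma)y\big)=\operatorname{tr}M+\langle y,M'y\rangle=0 .
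\]
For fixed $x$ and $z$, the second component of \eqref{Family} has this form. So does the third one in the variable $z$, because $\varrho$ and $\beta$ depend on $z$ only through $\tau$. The first component has zero divergence in $x$ by \eqref{Core}.

\textit{Transported quantities.} Let $D$ be the material derivative. We have $D\Pi=D\sigma=D\tau=0$, hence $D\varrho=D\xi=D\eta=0$. On the support of $\eta$ we have $\sigma\leq\frac34$ and $\Pi+\tau\leq\frac3{16}$. There $\gamma=0$ and $\varrho\leq\frac38$, so $Dy=\omega\xi y$ and
\[
D\langle e^{\omega t\xi},y\rangle=\omega\langle\xi e^{\omega t\xi},y\rangle+\omega\langle e^{\omega t\xi},\xi y\rangle=0
\]
by antisymmetry. Thus $D\beta=0$ everywhere.

\textit{Acceleration.} Using $\xi^2=q(\beta)^2=-1$, we obtain
\[
Du^{K,\omega}=-h(\varrho)^2\,\Big(\nabla\Pi,\ (\gamma+\omega)^2y,\ z\Big)=-h(\varrho)^2\,\nabla\varrho=-\nabla p^{K,\omega}.
\]
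Time enters only through $e^{\omega t\xi}$, which gives the periodicity.

2. The quaternions $\xi$ and $q(\beta)$ have norm one, and the support lies in a fixed compact set.

3. For $\omega=0$ we have $\beta=\eta y_0$. Moreover $\gamma\xi=\gamma\mathbf{i}$, since $h(\sigma)=0$ wherever $\gamma(\sigma)\neq0$. So the pair obtained for $\omega=0$ depends neither on $t$ nor on $K$, and we call it $(u^*,p^*)$. For fixed $K$, the formulas are jointly smooth in $(\omega,t,x,y,z)$ and have a fixed compact support in space. This gives the convergence.
\end{proof}

\subsection{Growth after a Quarter of a Period}

\begin{lem}\label{Growth}
For every $s>0$,
\[
\inf_{0<\omega\leq1/2}\Big\Vert u^{K,\omega}\Big(\frac{\pi}{2\omega}\Big)\Big\Vert_{H^s}\longrightarrow+\infty\quad\text{as }K\to+\infty .
\]
\end{lem}

\begin{proof}
Consider the non-empty bounded open set $E=\{\sigma<\frac12,\ \Pi+\tau<\frac18\}$. On $E$ we have $\eta=h(\varrho)=1$ and $\xi=q(K\sigma)$. At time $\pi/(2\omega)$ we have $e^{\omega t\xi}=\xi$. Hence the third component $w$ of the velocity satisfies, on $E$,
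\[
\langle w,\mathbf{j}z\rangle=|z|^2F(K\sigma,y),\qquad\text{where }F(\theta,y)=\sin(y_1\cos\theta+y_2\sin\theta).
\]
Call this function $W_K$. It does not depend on $\omega$.

Suppose that the lemma fails. The supports lie in a fixed compact set, so by Rellich's theorem $W_K$ converges strongly in $L^2(E)$ along some sequence $K\to\infty$.

For every continuous function $G(\theta,y)$ that is $2\pi$-periodic in $\theta$, the functions $G(K\sigma,y)$ converge weakly in $L^2(E)$ to the mean of $G$ in $\theta$. For trigonometric polynomials in $\theta$ this is the Riemann--Lebesgue lemma in the radial variable $\sigma$, and the general case follows by uniform approximation.

Now $F(\theta+\pi,y)=-F(\theta,y)$, so $W_K$ tends weakly to $0$. But the mean of $F^2$ is positive whenever $(y_1,y_2)\neq0$, so $\Vert W_K\Vert_{L^2(E)}$ has a positive limit. This contradicts the strong convergence.
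\end{proof}

\begin{prop}\label{Cell}
Let $B'$ be a ball, let $k\in\mathbb{N}$, and let $\varepsilon$, $s$, $S$ and $M$ be positive numbers. For every sufficiently large $T$, there is a $T$-periodic localized solution $(u,p)$ supported in $B'$ such that
\[
\sup_{\R\times\R^n}|u|\leq\varepsilon,\qquad\Vert(u,p)\Vert_{k,S}\leq\varepsilon,\qquad\Vert u(T/4)\Vert_{H^s}\geq M .
\]
\end{prop}

\begin{proof}
We take $(u,p)=\mathcal{S}_\lambda(u^{K,\omega},p^{K,\omega})$ and choose the parameters in the following order.

First, choose $r$ and $x_0$ so that the support is sent into $B'$. Next, choose $\lambda\leq1$ so small that
\[
C_{k,r}\,\lambda\,\big(\Vert(u^*,p^*)\Vert_{k,S}+1\big)\leq\varepsilon\qquad\text{and}\qquad\lambda r\sup_{K,\omega}\Vert u^{K,\omega}\Vert_{0,\infty}\leq\varepsilon .
\]
The spatial rescaling is now a fixed isomorphism of $H^s$. By Lemma \ref{Growth}, we can fix $K$ so that $\Vert u(\pi/(2\lambda\omega))\Vert_{H^s}\geq M$ for all $\omega\in(0,\frac12]$.

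Finally, take $\omega=2\pi/(\lambda T)$, so that $u$ is $T$-periodic and $\pi/(2\lambda\omega)=T/4$. For large $T$ we have $\omega\leq\frac12$, and the third point of Proposition \ref{FamilyProp} gives
\[
\Vert(u^{K,\omega},p^{K,\omega})\Vert_{k,S}\leq\Vert(u^*,p^*)\Vert_{k,S}+1 .
\]
We conclude with \eqref{ScalingBound}.
\end{proof}

\subsection{Proof of Theorem \ref{MainC}}

We glue cells with diverging periods and return at common multiples of the first periods. The same device gives recurrent solutions of Hamilton--Jacobi equations in \cite{Cha}.

\paragraph{Choice of the Cells.} Let $\zeta_j\in C_c^\infty(2B_j)$ be equal to $1$ on $B_j$, and let $M_j$ be the norm of the multiplication by $\zeta_j$ on $H^{1/j}$. Set $T_0=1$. By induction, Proposition \ref{Cell} gives an integer multiple $T_j\geq2T_{j-1}$ of $T_{j-1}$ and a $T_j$-periodic localized solution $(u_j,p_j)$, supported in $B_j$, such that
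\begin{equation}\label{Cells}
\sup|u_j|\leq2^{-j},\qquad\Vert(u_j,p_j)\Vert_{j,T_{j-1}}\leq2^{-j},\qquad\Vert u_j(T_j/4)\Vert_{H^{1/j}}\geq jM_j .
\end{equation}
By Lemma \ref{Gluing}, $(u,p)=\sum_j(u_j,p_j)$ is a localized solution. The partial sum of order $j$ is $T_j$-periodic, so the first bound of \eqref{Cells} proves the third point of the theorem.

\paragraph{Recurrence.} For $l\leq j$ we have $u_l(\pm T_j)=u_l(0)$. For $l>j$ we have $T_j\leq T_{l-1}$. The second bound of \eqref{Cells} therefore gives
\[
\Vert u(\pm T_j)-u(0)\Vert_{C^j}\leq2\sum_{l>j}2^{-l}=2^{1-j}.
\]

\paragraph{Growth.} We have $u_j=\zeta_ju$. Given $s>0$, the third bound of \eqref{Cells} shows that, for all $j\geq1/s$,
\[
\Vert u(T_j/4)\Vert_{H^s}\geq\Vert u(T_j/4)\Vert_{H^{1/j}}\geq M_j^{-1}\Vert u_j(T_j/4)\Vert_{H^{1/j}}\geq j .
\]
This proves the theorem on $\R^n$.

\paragraph{The Case of the Torus.} Let $n\geq5$. We use solutions that depend only on $t$ and on the first four coordinates $y\in\mathbb{H}$. As in the shear flows of DiPerna and Majda \cite{DM}, the remaining components of the velocity are then passive scalars. We replace \eqref{Family} by
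\[
u^{K,\omega}=\Big(\omega\,h(\sigma/2)\,\xi y,\ h(\sigma)\langle e^{\omega t\xi},y\rangle,\ 0,\dots,0\Big),\qquad p^{K,\omega}=-\omega^2\int_\sigma^\infty h(\sigma'/2)^2\,d\sigma' .
\]
The first component is divergence free and has acceleration $-\omega^2h(\sigma/2)^2y=-\nabla_yp^{K,\omega}$. The second one is transported, because $h(\sigma/2)=1$ on the support of $h(\sigma)$. So Proposition \ref{FamilyProp} holds, with supports and norms taken in the variable $y$, and with $u^*=(0,h(\sigma)y_0,0,\dots,0)$ and $p^*=0$.

At time $\pi/(2\omega)$, the second component equals $y_1\cos K\sigma+y_2\sin K\sigma$ on $\{\sigma<\frac12\}$. The proof of Lemma \ref{Growth} thus applies with $F=y_1\cos\theta+y_2\sin\theta$. Scaling and gluing in balls of $\R^4$ are unchanged. We carry them out inside the unit ball of $\R^4$ and extend the result periodically. \qed

\begin{rem}
\begin{enumerate}
\item The orbit of the solution in Theorem \ref{MainC} is relatively compact in $C^0$ and in $L^2$, by the third point. Thus a smooth Euler flow can be almost periodic in the energy space without being bounded in any $H^s$ with $s>0$.
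\item The dimension $n=9$ is missing from Theorem \ref{MainC} only because $\R$ has no isobaric core. We do not know whether the theorem holds on $\T^3$ or on $\T^4$.
\end{enumerate}
\end{rem}

\end{document}
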